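\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newcommand{\Search}{\textsc{Search}}
\newcommand{\Dig}{\textsc{Dig}}
\newcommand{\Run}{\textsc{Run}}

\title{Worst-Case Optimal Selection in an Explorable Heap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider an agent that walks along the edges of a heap-ordered binary tree, learns a key only by visiting its node, and must report the $N$th smallest key. Karp, Saks, and Wigderson posed this problem in 1986. We prove that the optimal worst-case number of moves for a deterministic agent with unrestricted memory is $\Theta(N\lg N)$. More precisely, if the $N$ smallest keys lie at depth at most $D$, then the optimum is
\[
\Theta(N\lg D)\qquad\text{when } 4\lg N\le D\le N.
\]
The best earlier upper bounds were $N\cdot 2^{O(\sqrt{\lg N})}$ deterministically and $O(N\lg^3N)$ with randomization. No superlinear lower bound was known without a restriction on memory.
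\end{abstract}

\section{Introduction}

A branch-and-bound procedure explores a tree whose lower bounds increase along every downward path. Always expanding the smallest bound minimizes the number of nodes expanded. But consecutive nodes can be far apart, and a solver must undo and redo its branching decisions to get from one to the other. We ask how little travel suffices.

In \emph{explorable heap selection} \cite{KSW86,BDHK24}, the input is an integer $N$ and an infinite binary tree with distinct real keys, each larger than the key of its parent. An agent starts at the root. In one \emph{move} it goes to the parent or a child of its current node and sees the key there. It must report the $N$th smallest key, and its cost is the number of moves. The best-first rule can cost $\Theta(N^2)$, for example when the small keys alternate between two paths.

If the agent could jump for free, Frederickson's algorithm \cite{Fre93} would solve the problem in $O(N)$ time. For a walking agent, Karp, Saks, and Wigderson \cite{KSW86} give a deterministic algorithm with $N\cdot2^{O(\sqrt{\lg N})}$ moves and $O(\lg^{2.5}N)$ words of memory. Borst, Dadush, Huiberts, and Kashaev \cite{BDHK24} give a randomized algorithm with $O(N\lg^3N)$ expected moves and $O(\lg N)$ words, provided the keys are fixed in advance. They also prove that an algorithm with $m$ words needs $\Omega(N\log_mN)$ moves, and they ask whether a superlinear lower bound holds when memory is unrestricted. In heuristic search, Helmert et al.\ \cite{HLLOS19} obtain a related bound of $O(N\lg C)$ expansions, where $C$ is the numerical value of the optimal cost.

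\paragraph{Our results.}
We parameterize the problem by an upper bound $D$ on the depth of the $N$ smallest keys, and we determine its deterministic complexity to be
\[
\Theta(N\lg D)\qquad\text{when } 4\lg N\le D\le N.
\]
Every heap satisfies the depth bound $D=N$, so the complexity of the original problem is $\Theta(N\lg N)$.

The algorithm only compares keys, does not need to know $D$, and remembers every key it sees. The lower bound allows arbitrary computation on the keys, unlimited memory, and knowledge of~$D$. It answers the question of Borst et al.\ for deterministic algorithms, and for randomized algorithms facing an adaptive adversary. It does not cover randomized algorithms on keys fixed in advance.

Both bounds have parallels in the external-memory tree layout of Demaine, Iacono, and Langerman \cite{DIL04}. They divide the space of a block among subtrees in proportion to weight, so that each block on a search path either covers many steps or sharply reduces the remaining weight. We divide a budget of \emph{time} among branches in proportion to weight, so that the walk to a branch is paid for by the work done there. Their weights are given, whereas ours should count only nodes among the $N$ smallest, and much of the algorithm serves to find such weights. Our hard instance, though adaptive, resembles their recursive tree of long paths. We also use two standard tools: depth-first search with a key threshold and a node budget \cite{KSW86,BDHK24,HLLOS19}, and the long-path decomposition \cite{BF04}.

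\section{Upper Bound}

The algorithm consists of nested calls whose \emph{scales} are powers of two. A call of scale $s$ walks $O(s)$ edges to reach a promising part of the tree, and then works there for $O(Rs)$ time, where $R=\Theta(\lg D)$. Because there are $O(\lg D)$ scales, all the walking can be paid for. The danger is that a call spends its time on keys that turn out to be too large. We arrange that such a call can be charged to $s$ of the $N$ smallest nodes, with $O(N)$ charges in total.

\subsection{Regions}

We compare nodes by their keys. Every node is its own ancestor and descendant, and $T_v$ is the subtree rooted at~$v$. The $N$ smallest nodes are \emph{good}. They form a subtree $G$ containing the root. Only the analysis refers to goodness.

To \emph{expand} a node is to visit its two children, which takes four moves. The \emph{frontier} is the set of visited nodes that have not been expanded; initially it consists of the root. We let the agent idle, and \emph{time} counts both moves and idle steps.

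A \emph{context} is a set $H$ of expanded nodes, called \emph{sealed}, that starts empty and can only grow. The \emph{root context} stays empty. There is also one context $H(b,r)$ for each scale $r$ and each node $b$ whose depth is a multiple of~$r$. For a visited node $v$, the \emph{region} $F(v,H)$ is the set of frontier nodes in $T_v$ with no ancestor in~$H$. We call $v$ \emph{open} in $H$ if $F(v,H)$ contains a good node. A node enters a region only by replacing its parent, and the parent of a good node is good. Hence:
\begin{equation}\label{permanent}
\text{once a visited node is not open in a context, it never is again.}
\end{equation}

If $x$ has depth $d\ge r$, its \emph{$r$-anchor} is its ancestor at depth $r(\lfloor d/r\rfloor-1)$. The distance from $x$ to its $r$-anchor lies in $[r,2r)$.

The \emph{long-path decomposition} partitions a finite tree into downward paths by joining every nonleaf to one child of maximum height. We call the paths that avoid the root \emph{twigs}. The \emph{weight} of a twig is its number of nodes, and the \emph{excess} of the tree is the total weight of its twigs. If a twig of weight $q$ hangs from a node $z$, then the other child of $z$ also starts a downward path of at least $q$ nodes.

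\subsection{Search Algorithm}

Fix an integer $R\ge1$. There are two procedures, \Search{} and \Dig. Each starts and ends at its first argument $b$, and neither leaves~$T_b$.

\paragraph{Searching.}
The call $\Search(b,s,H)$ requires that the depth of $b$ be a multiple of~$s$, and that $\min F(b,H)$ exist and lie at most $3s$ levels below~$b$. If $s=1$, it expands this minimum and returns.

Otherwise let $x_1<x_2<\cdots$ be the nodes of $F(b,H)$, and let $S_k$ be the union of the paths from $b$ to $x_1,\dots,x_k$. Choose the least $k\ge1$ such that $S_k$ has excess at least $s$, or $x_{k+1}$ does not exist, or $x_{k+1}$ is more than $3s$ levels below~$b$. Put $S=S_k$, and let $\tau$ be the key of $x_{k+1}$, or $\infty$ if there is no such node. The leaves of $S$ are $x_1,\dots,x_k$. If $k>1$, then $S_{k-1}$ has at most $(3s+1)+(s-1)$ nodes. So in all cases $|S|\le7s$.

The agent now \emph{probes}. It tours $S$, and from each leaf it expands, depth first, the descendants with keys less than~$\tau$. It returns to $b$ when it has expanded $s$ nodes or run out of such nodes. The probe takes $O(s)$ time. If it expands fewer than $s$ nodes, then $\tau$ is finite and $x_{k+1}$ has become the minimum of the region. There are three outcomes.

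\begin{description}
\item[Crowded:] the probe expanded $s$ nodes. Repeat the following step. Let $x=\min F(b,H)$. Return if $Rs$ time has elapsed in this call, or if at least $s$ of the nodes expanded during this call are smaller than~$x$. Otherwise let $b'$ be the $(s/2)$-anchor of $x$, or let $b'=b$ if $x$ is fewer than $s/2$ levels below~$b$. Walk to $b'$, call $\Search(b',s/2,H)$, and walk back.

\item[Wide:] the probe expanded fewer than $s$ nodes, and $S$ has excess at least~$s$. We divide the time among the twigs of $S$ in proportion to weight. For each twig $P$ of weight $q\ge2$, let $r_P$ be the largest power of two that is at most $\min\{q,s\}/2$, and let $b_P$ be the $r_P$-anchor of the leaf of~$P$. Because $q\le 3s$,
\begin{equation}\label{share}
q/6\le r_P\le q/2,
\end{equation}
and in particular $b_P$ lies on~$P$. Tour $S$ once more. On reaching $b_P$ in postorder, call $\Dig(b_P,r_P)$, unless $Rs$ time has already elapsed in this call.

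\item[Blocked:] neither of the above holds. Return. In this case the minimum of the region is more than $3s$ levels below~$b$.
\end{description}

\paragraph{Digging.}
The call $\Dig(b,r)$ uses its own context $H=H(b,r)$, regardless of the context of its caller. To \emph{seal} means the following: while $F(b,H)$ is nonempty and its minimum is more than $3r$ levels below $b$, add to $H$ the ancestor of that minimum exactly $2r$ levels below~$b$. Sealing takes no moves.

The call begins by sealing. Then, until $Rr$ time has elapsed, it repeats the following step. If $F(b,H)$ is empty, it idles. Otherwise it calls $\Search(b,r,H)$ and seals again.

\medskip
Every call meets the requirements of \Search. The calls inside a search have strictly smaller scale than the search. It follows that two searches of the same scale are disjoint in time, and that a search's context does not change while it runs. During a search, therefore, its region stays nonempty and the minimum of the region never decreases.

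\paragraph{The top level.}
For a scale $\sigma$, the procedure $\Run(\sigma)$ starts from scratch and repeatedly calls $\Search(\text{root},\sigma,\emptyset)$. It stops with the answer once $N$ expanded nodes are smaller than every frontier node, which happens exactly when no frontier node is good. Failing that, it gives up if the smallest frontier node has depth greater than~$3\sigma$.

\subsection{Analysis: A Single Call}

Consider a crowded search of scale~$s$. We claim that the paths from $b$ to the nodes $x$ for which it makes subcalls have at most $8s$ nodes in their union. Let $x^*$ be the node used for any one subcall. Let $Z$ be the set of nodes smaller than $x^*$ that have been expanded during the call up to that point. Then $|Z|<s$. The probe expanded $s$ nodes smaller than $\tau$, so $x^*<\tau$.

Any node $x$ used so far satisfies $x\le x^*<\tau$, and hence descends from a leaf of~$S$. Every node on the path from that leaf to $x$, other than $x^*$, is smaller than $x^*$ and has been expanded during the call. The union of the paths thus lies in $S\cup Z\cup\{x^*\}$, which proves the claim.

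This claim has two consequences. First, each walk between subcalls takes $O(s)$ time. A search starts no subcall after time $Rs$, and a dig of scale $r$ starts none after time~$Rr$. So the maximum duration $t(s)$ of a search satisfies $t(s)\le \frac32Rs+O(s)+\max_{r\le s/2}t(r)$, and
\begin{equation}\label{duration}
\text{every call of scale $s$ takes $O(Rs)$ time.}
\end{equation}
Here and below, the hidden constants do not depend on~$R$.

Second, a crowded search uses at most $17$ distinct nodes~$b'$. Indeed, each $b'\ne b$ has depth divisible by $s/2$ and starts a downward path of $s/2$ nodes in the union, and these paths are disjoint. We deduce that
\begin{equation}\label{runs}
\text{a crowded search makes fewer than $2^{17}$ blocked subcalls in a row.}
\end{equation}
To see this, put $r=s/2$, and suppose two calls in a run of blocked subcalls use the same~$b'$. After the first, $y=\min F(b',H)$ is more than $3r$ levels below~$b'$. Before the second, the minimum of this region is fewer than $2r$ levels below~$b'$. So some call between them expanded~$y$. That call did nothing but probe, and the only nodes of the existing frontier that a probe expands are at most $3r$ levels below its starting node. Its starting node is therefore deeper than~$b'$.

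Thus any two occurrences of a node in the run are separated by a deeper node. In such a sequence a deepest node occurs only once. Splitting there and applying induction shows that a sequence on $K$ distinct nodes has length less than~$2^K$.

\subsection{Analysis: Forks}

A call is \emph{exhausted} if its starting node is not open in its context when the call ends. It is \emph{wasted} if it is exhausted and lies inside no other exhausted call. It is \emph{regular} if it is not exhausted and lies inside no exhausted call. Every subcall of a regular call is regular or wasted. By~\eqref{permanent}, the minimum of a regular call's region is good throughout the call.

In particular, in a regular wide search the node $x_{k+1}$ is good, so $S\subseteq G$. This is the purpose of the probe: it certifies that the weights by which we divide the time count only good nodes.

Sealing hides good nodes from a dig, and the dig may lose time as a result. We show that this affects only nodes close to a place where $G$ splits into two long branches, and that there are few such nodes.

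Let $G_r$ be the set of nodes that start a downward path of $r$ good nodes. An \emph{$r$-fork} is a node with both children in $G_r$. Let $f_r$ be the number of $r$-forks. In the long-path decomposition of $G$, each $r$-fork has its own twig of weight at least $r$ hanging from it. The powers of two up to $q$ sum to less than $2q$, so summing over scales gives
\begin{equation}\label{forks}
\sum_r r f_r\le 2N.
\end{equation}

Let $Q_r$ be the set of nodes of $G_r$ that lie between $1$ and $8r$ levels below some $r$-fork. The set $G_r$ is closed under taking ancestors and branches only at $r$-forks. So a node of $Q_r$ is determined by the nearest $r$-fork strictly above it, the child of that fork that leads to it, and its distance from the fork. Hence
\begin{equation}\label{near}
|Q_r|\le16rf_r,\qquad
|\{v\in Q_r: r\text{ divides the depth of }v\}|\le16f_r.
\end{equation}

We use these sets through the following fact.
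\begin{quote}
$(*)$ Suppose some regular search calls $\Dig(b,r)$. If $u$ is ever added to $H(b,r)$ while $T_u$ contains a good frontier node, then the whole path from $b$ to $u$ lies in~$Q_r$.
\end{quote}
All nodes of $H(b,r)$ have the same depth, so that good frontier node was in the region just before $u$ was added. The minimum of the region was therefore good. This minimum lies more than $r$ levels below $u$, so $u$ and its ancestors are in~$G_r$. Next, $b$ lies on a twig of a tree $S\subseteq G$, and by~\eqref{share} the weight of this twig is between $2r$ and~$6r$. The twig thus hangs from an $r$-fork, which is between $1$ and $6r$ levels above~$b$. Since $u$ is $2r$ levels below $b$, fact $(*)$ follows.

\subsection{Analysis: Wasted Calls}

Fix any finite number of complete top-level calls of $\Run(\sigma)$. We prove that
\begin{equation}\label{waste}
\text{the scales of the wasted calls sum to } O(N+\sigma).
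\end{equation}
Only the last top-level call can be wasted, and it contributes~$\sigma$. By~\eqref{permanent}, a search called by a regular dig is not exhausted. Two kinds of wasted call remain. To each such call $X$ we assign a path $\pi_X$ and a moment~$t_X$.

\begin{itemize}
\item Suppose $X$ is a search called by a regular crowded search. Then $b'\ne b$, or else the caller would be exhausted too. Let $\pi_X$ be the path from $b'$ to $x$, and let $t_X$ be the start of~$X$.
\item Suppose $X$ is $\Dig(b_P,r_P)$, called by a regular wide search. Let $\pi_X$ be the part of $P$ from $b_P$ to its leaf, and let $t_X$ be the start of the \emph{caller}. This path ends fewer than $2r_P$ levels below $b_P$, so it contains no node of $H(b_P,r_P)$.
\end{itemize}
In both cases $\pi_X$ has more nodes than the scale of~$X$. At the moment $t_X$, it ends at a good frontier node with no sealed ancestor in the context of~$X$. So each node of $\pi_X$ is open in that context at $t_X$, and is no longer open in it when $X$ ends. It suffices to show that $\sum_X|\pi_X|=O(N)$.

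Wasted calls are disjoint in time. We claim that if $X$ precedes $Y$ and $\pi_X$ meets $\pi_Y$, then $X$ ends no later than~$t_Y$. Otherwise $Y$ is a dig for some twig $P$, and $X$ occurs within the caller of~$Y$. Then $X$ is, or lies inside, the dig for an earlier twig $P'$ of that caller, so $\pi_X\subseteq T_{b_{P'}}$. The twig $P$ does not contain $b_{P'}$. If it met $T_{b_{P'}}$, it would lie entirely in that subtree, and $b_P$ would precede $b_{P'}$ in postorder. So $\pi_Y\subseteq P$ is disjoint from $\pi_X$, a contradiction.

Now fix a good node $v$, and let $X_1,\dots,X_m$, in order, be the wasted calls whose paths contain it. By the claim and~\eqref{permanent}, these calls have distinct contexts.

Let $i<m$. At $t_{X_{i+1}}$ the node $v$ is open in the root context, so by~\eqref{permanent} it is also open there when $X_i$ ends. At that point it is not open in the context of~$X_i$. That context is thus some $H(b,r)$, and it contains an ancestor $u$ of a good frontier node of~$T_v$. No node of $H(b,r)$ is an ancestor of~$v$. If $X_i$ is a search, this holds because its context did not change and $v$ was open at the start. If $X_i$ is a dig, it holds because $v$ is fewer than $2r$ levels below~$b$. So $v$ lies on the path from $b$ to $u$, strictly above~$u$.

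By~\eqref{permanent}, $T_u$ contained a good frontier node when $u$ was sealed. Moreover $X_i$ is a call $\Dig(b,r)$ or lies inside one, and the caller of that dig is regular. Fact $(*)$ now gives $v\in Q_r$. For given $v$ and $r$ there are at most two choices for $b$, because its depth is a multiple of $r$ and it is fewer than $2r$ levels above~$v$. Hence $m\le1+2\,|\{r:v\in Q_r\}|$. By \eqref{forks} and~\eqref{near},
\[
\sum_X|\pi_X|\le N+2\sum_r|Q_r|\le65N,
\]
which proves~\eqref{waste}.

\subsection{Analysis: Regular Calls}

Let $M$ be the total time of the top-level calls fixed above, and let $h=1+\lg\sigma$ be the number of scales. We prove that
\begin{equation}\label{regular}
\text{the scales of the regular searches sum to } O\bigl(h\,(N+M/R)+\sigma\bigr).
\end{equation}

First consider a regular search of scale $s$ that is not blocked. Suppose it takes time $t$ and expands $g$ good nodes, counting its subcalls. We claim that
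\[
t/R+g\ge s/6.
\]
If $s=1$, then $g=1$. A crowded search ends either with $t\ge Rs$, or with $s$ expanded nodes smaller than the minimum of its region, which is good. A wide search that skips a dig has $t\ge Rs$. In any other wide search, each twig of weight $q\ge2$ receives at least $Rq/6$ time by~\eqref{share}, and each twig of weight $1$ is a good leaf expanded by the probe. The weights sum to at least $s$, so the claim holds.

Searches of one scale are disjoint in time, and each node is expanded only once. The scales of the unblocked regular searches therefore sum to at most $6h(N+M/R)$.

We bound the blocked regular searches according to their callers.
\begin{itemize}
\item Only the last top-level call can be blocked, and it contributes~$\sigma$.
\item A blocked search made by a regular $\Dig(b,r)$ is followed by the sealing of an ancestor $u$ of a good frontier node. By $(*)$ we have $u\in Q_r$, and the depth of $u$ is a multiple of~$r$. The pair $(u,r)$ determines $b$, so it occurs only once. By \eqref{forks} and~\eqref{near}, these searches contribute at most $\sum_r16rf_r\le32N$.
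\item Group the blocked subcalls of each regular crowded search into maximal runs. Charge a run to the subcall that follows it, or to the caller if none follows. The call charged is either wasted, or regular and unblocked. By~\eqref{runs}, its total charge is at most a constant times its scale.
\end{itemize}
Together with~\eqref{waste}, these bounds prove~\eqref{regular}.

\subsection{Putting It Together}

Every unit of time is spent either inside a wasted call, or by a regular call outside its subcalls. By \eqref{duration} and~\eqref{waste}, the first kind totals $O(R(N+\sigma))$.

A regular dig never idles, so it spends no time outside its subcalls. A regular search of scale $s$ spends $O(s)$ time outside its subcalls, plus $O(s)$ for each search of scale $s/2$ that it calls in the crowded case. Those searches are regular or wasted. So by \eqref{waste} and~\eqref{regular}, there is an absolute integer constant $c$ such that
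\[
M\le c\,\bigl(R\,(N+\sigma)+h\,(N+M/R)\bigr).
\]
Setting $R=2ch$ gives $M=O(h(N+\sigma))$. This holds for any number of top-level calls, and each call takes positive time. Hence $\Run(\sigma)$ stops within $O((N+\sigma)(1+\lg\sigma))$ moves.

The run gives up only if some good node has depth greater than~$3\sigma$. We try $\sigma=\min\{2^{2^i},2^{\lceil\lg N\rceil}\}$ for $i=0,1,2,\dots$. The $i$th run costs $O(N2^i)$ moves. Good nodes have depth at most $\min\{D,N\}$, so a run succeeds no later than the first $i$ with $2^{2^i}\ge D$. For that $i$ we have $2^i\le2\lg D$, and the costs form a geometric series.

\begin{theorem}\label{upper}
There is a deterministic comparison-based algorithm that, given $N$, finds the $N$th smallest key of an explorable heap in $O(N\lg D)$ moves whenever the $N$ smallest keys lie at depth at most $D$, where $D\ge2$ need not be known. In particular, it uses $O(N\lg N)$ moves on every heap.
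\end{theorem}

\section{Lower Bound}

\subsection{Live Nodes}

We describe an adversary that chooses each key when its node is first visited. It labels each visited node \emph{live} or \emph{dead}, and it keeps every live key smaller than every dead key. The root is live, with key~$0$. The adversary has three operations.
\begin{enumerate}
\item It may declare a newly visited node dead. The node receives a key larger than all earlier keys.
\item It may declare a newly visited node live, provided its parent is live. The node receives a key above all live keys and below all dead keys.
\item It may \emph{roll back} to an earlier moment. Every live node first visited after that moment becomes dead, and no key changes.
\end{enumerate}
Live keys increase with the time of first visit, so a rollback kills the largest live keys and preserves the invariant. Heap order is preserved as well. In particular, every ancestor of a live node is live.

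Call a position \emph{undecided} if there are fewer than $N$ live nodes, all at depth at most $D$, and some unvisited node $w$ of depth at most $D-\lg N$ has a live parent. A correct algorithm cannot stop in an undecided position. Indeed, $T_w$ is entirely unvisited and has at least $N$ nodes of depth at most~$D$. Give its first nodes in breadth-first order increasing keys between the live keys and the dead keys, until these nodes and the live ones number exactly~$N$. Give all other unvisited nodes large keys, in heap order. The result is a heap whose $N$ smallest keys lie at depth at most $D$, and its $N$th smallest key can be any number in an open interval.

\subsection{Construction}

The construction presents the agent with a dilemma at every scale. If it switches often between two branches, it pays for the walk. If it stays long in one branch, the adversary rolls back that stay.

A \emph{gadget of level $0$} is an infinite downward path from its root. A \emph{gadget of level $j\ge1$} has a root and a \emph{junction}, which initially coincide. From each child of the junction descends a \emph{stalk}, a path of $4^{j-1}$ nodes. One child of the last node of each stalk is the root of a gadget of level $j-1$. The subtrees rooted at the two children of the junction are the \emph{sides} of the gadget.

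The \emph{skeleton} of a level-$j$ gadget consists of its junction, its stalks, and the skeletons of its two subgadgets. A level-$0$ gadget has an empty skeleton. By induction the skeleton has
\[
1+2\cdot4^{j-1}+2(4^{j-1}-1)=4^j-1
\]
nodes.

Assume $N\ge16$ and $4\lg N\le D\le N$. Put
\[
W=\lfloor D/2\rfloor,\qquad k=\lceil\lg(N/W)\rceil,\qquad L=\lfloor\log_4W\rfloor-1.
\]
Then $1\le k\le\lg N$, $L\ge0$, $2^kW\ge N$, and $2^k4^L\le N/2$. Place a gadget of level $L$ at each of the $2^k$ nodes of depth $k$, and count the nodes above them as skeleton too.

A \emph{ray} is the infinite path that starts at the root of the heap and follows a current level-$0$ gadget. A newly visited node is declared live if it lies on a ray, and dead otherwise. A \emph{stay} in a subtree is a maximal sequence of consecutive moves that end in that subtree. Put
\[
\rho_j=1+j/4,\qquad q_j=\rho_j4^j.
\]
After each move the adversary applies two rules, in order.

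\begin{description}
\item[Reset.] Suppose a stay in a side of a current gadget of level $j\ge1$ has reached $q_j$ moves. If several gadgets qualify, take the outermost. Roll back to just before this stay. Choose a ray through the other side, and move the gadget's junction to the first unvisited node of that ray. Discard the gadget's old stalks and subgadgets, and build new ones below the new junction.
\item[Retirement.] If a subtree rooted at depth $k$ contains $W$ live nodes, discard its gadget permanently.
\end{description}

All visited nodes on a ray are live. This holds initially, and a reset preserves it, because the nodes killed lie in the abandoned side and no ray enters that side afterward. So the adversary uses only the three permitted operations. Note also that new sides and new subgadgets are always created in unvisited subtrees.

\subsection{Analysis}

Let $\Phi$ be the number of live nodes plus the number of unvisited nodes in the current skeletons. Initially $\Phi<2^k4^L\le N/2$. The first visit to a skeleton node leaves $\Phi$ unchanged, and retirement cannot increase it. We prove the following by induction on~$j$.
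\begin{quote}
Consider the first $t$ moves of a stay in the subtree at the root of a level-$j$ gadget. If the gadget has not been discarded, then these moves, with the resets they trigger, increase $\Phi$ by at most $t/\rho_j$.
\end{quote}
For $j=0$, each move creates at most one live node, and $\rho_0=1$.

Let $j\ge1$. Moves that end outside the gadget's current sides do not change~$\Phi$. Divide the other moves into stays in the sides, where a stay is cut off by a reset of the gadget or by the end of the $t$ moves. It suffices to show that such a stay of $t'$ moves increases $\Phi$ by at most $t'/\rho_j$.

Suppose the stay ends in a reset of this gadget, so that $t'=q_j$. After the reset, the live nodes are exactly those that were live before the stay. The gadget has $4^j-1$ unvisited skeleton nodes, and nothing outside it has changed. The increase is therefore less than $4^j=t'/\rho_j$.

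Otherwise $t'<q_j$, and the subgadget in this side survives the stay. Only moves into the subgadget's subtree can change~$\Phi$. If there are any, the agent first spends at least $4^{j-1}$ moves on the stalk. By induction the increase is at most
\[
\frac{t'-4^{j-1}}{\rho_{j-1}}
\;\le\;\frac{t'}{\rho_{j-1}}\left(1-\frac{4^{j-1}}{q_j}\right)
\;=\;\frac{t'}{\rho_{j-1}}\cdot\frac{\rho_j-1/4}{\rho_j}
\;=\;\frac{t'}{\rho_j}.
\]
This completes the induction.

Apply the claim to each stay in a level-$L$ gadget, up to its retirement. No other move changes $\Phi$, so after $t$ moves $\Phi<N/2+t/\rho_L$. For $t\le\rho_LN/2$ there are thus fewer than $N$ live nodes.

A retired subtree keeps its $W$ live nodes, and $2^kW\ge N$, so some gadget has not retired. No subtree rooted at depth $k$ ever has more than $W$ live nodes. Hence every live node, and the first unvisited node of every ray, has depth at most
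\[
k+W\le\lg N+D/2\le D-\lg N.
\]
The position is therefore undecided throughout the first $\rho_LN/2=\Omega(N\lg D)$ moves. Completing the heap at that point, as in Section~3.1, yields the hard instance.

\begin{theorem}\label{lower}
Let $N\ge16$ and $4\lg N\le D\le N$. Every deterministic algorithm for explorable heap selection makes $\Omega(N\lg D)$ moves on some heap whose $N$ smallest keys lie at depth at most $D$, even if it knows $D$ and has unlimited memory. In particular, $\Omega(N\lg N)$ moves are necessary in the worst case.
\end{theorem}

\section{Alternate Models}

Our adversary reacts only to the agent's moves. Theorem~\ref{lower} therefore also holds for an always-correct randomized algorithm, for every outcome of its random choices, when the keys may be chosen adaptively. If instead the keys are fixed in advance, Theorem~\ref{upper} improves the $O(N\lg^3N)$ moves of Borst et al.\ to $O(N\lg N)$, but the only lower bound we know with unrestricted memory is $\Omega(N)$. It remains open whether randomization helps in that setting.

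We have counted only moves, and our algorithm stores everything it sees, up to $O(N\lg D)$ keys. The algorithms of \cite{KSW86,BDHK24} use polylogarithmic memory, and for that amount of memory the bound of \cite{BDHK24} gives $\Omega(N\lg N/\lg\lg N)$ moves. Theorem~\ref{lower} raises this to $\Omega(N\lg N)$ for deterministic algorithms. We do not know whether $O(N\lg N)$ moves can be achieved with so little memory.

Finally, a branch-and-bound solver often learns the bounds of both children when it reaches their parent. Our agent can simulate this with four extra moves per node visited, so both theorems hold in that model as well.

\end{document}
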